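\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}
\hypersetup{pdfborder={0 0 0}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\rca}{\mathsf{RCA}_0}
\newcommand{\aca}{\mathsf{ACA}_0}
\newcommand{\acap}{\mathsf{ACA}_0'}
\newcommand{\acaplus}{\mathsf{ACA}_0^+}
\newcommand{\HT}{\mathsf{HT}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\link}{\rightsquigarrow}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Hindman's theorem for bounded sums and two colors]{Hindman's theorem for bounded sums and two colors\\ follows from arithmetic comprehension}
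\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hindman's theorem for sums of at most $n$ terms ($\HT^{\leq n}_k$) states that every $k$-coloring of the positive integers admits an infinite set whose sums of at most $n$ distinct elements have the same color. Its published proofs all go through the full theorem of Hindman, and so use $\acaplus$. Blass asked whether bounding the length of the sums lowers the complexity of the solutions. In this paper, we prove $\HT^{\leq n}_2$ in $\aca$ for every~$n$. In particular, every computable 2-coloring has an arithmetic solution, and $(\forall n)\HT^{\leq n}_2$ does not imply $\acaplus$. For arbitrarily many colors, we obtain the same conclusion up to a translation of the set of sums. The proofs use no idempotent ultrafilter. They rest on a replacement property for minimal subshifts, which we derive from the Hales--Jewett theorem.
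\end{abstract}

\maketitle

\section{Introduction}

A finite partition cannot destroy a structure which is rich enough: one of the parts keeps a copy of it. Ramsey's theorem expresses this idea for complete hypergraphs, the tree theorem for the binary tree, and Hindman's theorem for the addition of integers. In this paper, we study the restrictions of Hindman's theorem to sums of bounded length. Our main theorem says that for two colors, each of these restrictions can be proved from arithmetic comprehension.

The setting is \emph{reverse mathematics}, which looks for the set existence axioms needed to prove a given theorem, over a base theory $\rca$ corresponding to computable constructions. Three extensions of $\rca$ play a role here. The arithmetic comprehension axiom $\aca$ asserts that every set has a Turing jump, $\acap$ that it has an $n$th jump for every~$n$, and $\acaplus$ that it has an $\omega$th jump. The arithmetic sets form an $\omega$-model of the first two systems but not of the third. We refer to Simpson~\cite{Simpson} for background.

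\subsection{Ramsey-type theorems and arithmetic comprehension}

A basic question about a Ramsey-type theorem is its position with respect to $\aca$. For the tree theorem for pairs, Patey~\cite{Patey} proved that it is strictly stronger than Ramsey's theorem for pairs and asked whether it reaches $\aca$. Dzhafarov and Patey~\cite{DP} then showed that it does not. For the additive theorems, the difficulty is on the other side: it is not clear that $\aca$ suffices.

We write $\N$ for the positive integers. Given $H \subseteq \N$, we let $\FS(H)$ be the set of non-empty finite sums of distinct elements of~$H$, and $\FS^{\leq n}(H)$ be the set of those sums having at most $n$ terms.

\begin{definition}[Hindman's theorem]
$\HT$ is the statement ``For every $k$ and every coloring $f : \N \to k$, there is an infinite set $H$ such that $\FS(H)$ is monochromatic''. The statement $\HT^{\leq n}_k$ is obtained by fixing $k$ and replacing $\FS(H)$ with $\FS^{\leq n}(H)$.
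\end{definition}

Blass, Hirst and Simpson~\cite{BHS} proved that Hindman's theorem~\cite{Hindman} follows from $\acaplus$ and implies $\aca$. Towsner~\cite{Towsner} gave a short combinatorial proof with the same upper bound. Recently, Liu and Patey~\cite{LP} showed that no arithmetic instance has all its solutions computing $\emptyset^{(\omega)}$. Their argument does not produce arithmetic solutions.

\subsection{Sums of bounded length}

Sums of \emph{exactly} $n$ terms are handled by Ramsey's theorem. Making sums of different lengths agree is much harder. Hindman, Leader and Strauss~\cite{HLS} asked for a proof of the restriction to at most two terms which does not also prove~$\HT$ (see~\cite{CD} for a recent discussion). Blass~\cite{Blass} asked whether a bound on the length of the sums yields solutions of lower complexity.

Dzhafarov, Jockusch, Solomon and Westrick~\cite{DJSW} proved that $\HT^{\leq 2}_2$ has a computable instance with no computable solution, and that $\HT^{\leq 3}_3$ implies $\aca$. Carlucci, Ko{\l}odziejczyk, Lepore and Zdanowski~\cite{CKLZ} proved that $\HT^{\leq 2}_4$ implies $\aca$. Bompard, Liu and Patey~\cite{BLP} showed that an iterated version of the restriction to two terms implies~$\HT$. In the other direction, Carlucci~\cite{Carlucci} proved in $\aca$ some variants in which the allowed lengths depend on the coloring. For $\HT^{\leq n}_k$ itself, the best published upper bound is $\acaplus$, even when $n = k = 2$. We prove the following theorem.

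\begin{theorem}[Main result]\label{thm:main}
For every standard $n \geq 1$, $\aca$ proves that for every set $A \subseteq \N$, there is an infinite set $H \subseteq \N$ such that
\[
\FS^{\leq n}(H) \subseteq A \qquad \text{or} \qquad \FS(H) \cap A = \emptyset.
\]
In particular, $\aca \vdash \HT^{\leq n}_2$.
\end{theorem}

It follows that every 2-coloring $f$ has a solution to $\HT^{\leq n}_2$ computable from $O(n)$ jumps of~$f$, and that $(\forall n)\HT^{\leq n}_2$ does not imply $\acaplus$ (Corollary~\ref{cor:jumps}). This answers the question of Blass for two colors and every length. We do not obtain $\HT^{\leq n}_k$ for $k \geq 3$, for a reason explained in section~\ref{sect:questions}. The method does apply to any number of colors if one allows a translation.

\begin{theorem}\label{thm:translate}
$\aca$ proves that for every $n$ and every piecewise syndetic set $A \subseteq \N$, there are an integer $t$ and an infinite set $H \subseteq \N$ such that $t + \FS^{\leq n}(H) \subseteq A$. In particular, for every $n$, every finite coloring of $\N$ has a monochromatic set of this form.
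\end{theorem}

\subsection{Designing an arithmetic largeness property}

A solution is built one element at a time, and each element puts new constraints on the later ones. As in the separations of~\cite{Patey}, the real work is to find a property which can be propagated from one step to the next. Here the property must say that the constraints leave enough room to continue, and it must be arithmetic.

In the dynamical proof of Hindman's theorem by Furstenberg and Weiss~\cite{FW}, the constraints are neighborhoods of a uniformly recurrent point which is proximal to the coloring. Finding this point is the expensive step. We settle for a point satisfying a finitary form of proximality, which exists by compactness. In exchange, our constraints will only be neighborhoods of an arithmetic progression, and the progression moves during the construction.

Several ideas are borrowed. The encoding of bounded sums by tuples of open sets, and the use of $T \times T^2 \times \dots \times T^n$ to move these tuples, come from the Erd\H{o}s progressions and progressive measures of Kra, Moreira, Richter and Robertson~\cite{KMRR1,KMRR2}. Their ergodic methods yield the conclusion of Theorem~\ref{thm:translate} for sets of positive density. What is new in both our theorems is the logical bound, since classically they are consequences of Hindman's theorem and its dynamical proof. The relation studied in section~\ref{sect:replacement} is the higher-order regionally proximal relation of Host, Kra and Maass~\cite{HKM}, which Shao and Ye~\cite{SY} proved to be an equivalence relation. The replacement property is a relative of the theorem of Glasner, Huang, Shao, Weiss and Ye~\cite{GHSWY} on topological characteristic factors. The arguments of~\cite{SY,GHSWY} rely on minimal idempotents, which we cannot use, so we prove what we need directly. Last, the alternative between making progress and finding a set of finite sums which omits a color appears in Towsner's proof~\cite{Towsner}.

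\subsection{Definitions and notation}

\emph{Large sets}.
Given $P, F \subseteq \Z^d$, we write $P - F = \{p - \sigma : p \in P, \sigma \in F\}$. The set $P$ is \emph{thick} if it contains a translate of every finite subset of $\Z^d$. It is \emph{syndetic} if $P - F = \Z^d$ for some finite~$F$, and \emph{piecewise syndetic} if $P - F$ is thick for some finite~$F$. A thick set meets every syndetic set. A \emph{form} is a linear map $\Z^d \to \Z$. We write $[r] = \{1, \dots, r\}$. Given a tuple $\vec e = (e_1, \dots, e_r)$ of integers or of vectors and $\alpha \subseteq [r]$, we let $e_\alpha = \sum_{i \in \alpha} e_i$. The letter $\alpha$ always denotes a non-empty set.

\emph{Shifts}.
Let $X = 2^{\Z}$, let $T$ be the shift $(Tz)(i) = z(i+1)$, and let $K = \{z \in X : z(0) = 1\}$. We consider spaces $X^j$ equipped with a product $S$ of powers of~$T$, in particular
\[
\Delta = T \times T \qquad \text{and} \qquad \tau_j = T \times T^2 \times \dots \times T^j.
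\]
We write $N_S(z, U) = \{t \in \Z : S^t z \in U\}$, and $\omega_S(z)$ for the set of limit points of $S^t z$ as $t \to +\infty$. We omit $S$ when $S = T$. A set $C$ is \emph{invariant} if $SC = C$, and \emph{minimal} if it is minimal among the non-empty closed invariant sets. A minimal set is covered by finitely many translates of any of its non-empty relatively open subsets. Each of its points $z$ is therefore \emph{uniformly recurrent}, that is, $N_S(z,U)$ is empty or syndetic for every clopen set~$U$. Given a closed set or a point $C$, we let $[C]_s$ be the set of points which agree on $[-s,s]$, in every coordinate, with some point of~$C$. These clopen sets form a decreasing basis of neighborhoods of~$C$.

\emph{Formalization}.
All the lemmas below, and Theorem~\ref{thm:replacement}, are proved in $\aca$, with every numerical parameter read as a variable. Clopen sets are finite objects, and a closed set is coded by the collection of clopen sets which meet it. Arithmetic comprehension provides closures of sequences, countable intersections and projections of closed sets, as well as compactness and sequential compactness. It also provides a minimal subset of any non-empty closed invariant set (see~\cite{BHS}): go through the clopen sets in order, and remove all the translates of the current one whenever this leaves a non-empty set. Each decision is arithmetic in the initial set and the finite list of earlier decisions. Unless stated otherwise, our inductions are on arithmetic formulas. The only Ramsey-type results we use are the Hales--Jewett theorem and the finite version of the finite unions theorem~\cite{GRS}, both provable in~$\aca$.

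\section{Bounded sums and progressive families}\label{sect:progressive}

We first isolate the property that the construction has to preserve. A set $A \subseteq \N$ is identified with its characteristic function $x \in X$, so that $A = N(x,K)$. A \emph{condition} is a tuple $\vec U = (U_1, \dots, U_n)$ of clopen subsets of~$X$. It represents the promise that $T^u x \in U_i$ whenever $u$ is a sum of $i$ elements yet to be chosen. If we choose an element $b$, the new promise is
\[
\vec U^b = (U_1 \cap T^{-b}U_2,\ \dots,\ U_{n-1} \cap T^{-b}U_n,\ U_n).
\]

\begin{definition}[Progressive family]
A set $\Lcal$ of conditions is \emph{progressive} for $x$ if for every $\vec U \in \Lcal$, there are infinitely many $b \in \N$ such that $T^b x \in U_1$ and $\vec U^b \in \Lcal$.
\end{definition}

\begin{lemma}\label{lem:construction}
If $\Lcal$ is progressive for $x$ and contains the condition $(U, \dots, U)$ of length~$n$, then there is an infinite set $H \subseteq \N$ such that $\FS^{\leq n}(H) \subseteq N(x,U)$.
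\end{lemma}
\begin{proof}
Let $\vec U_0 = (U, \dots, U)$. Given $\vec U_s = (U_{s,1}, \dots, U_{s,n}) \in \Lcal$, let $h_s$ be the least positive integer, larger than the previous ones, such that $T^{h_s}x \in U_{s,1}$ and $\vec U_s^{h_s} \in \Lcal$. Let $\vec U_{s+1} = \vec U_s^{h_s}$. Note that $U_{s,i}$ decreases with~$s$.

We show by induction on $i \leq n$ that $T^{h_{s_1} + \dots + h_{s_i}}x \in U_{s_1,i}$ whenever $s_1 < \dots < s_i$. For $i = 1$, this is the choice of $h_{s_1}$. For $i > 1$, the induction hypothesis gives
\[
T^{h_{s_2} + \dots + h_{s_i}}x \in U_{s_2,i-1} \subseteq U_{s_1+1,i-1} \subseteq T^{-h_{s_1}}U_{s_1,i}.
\]
Since $U_{s_1,i} \subseteq U$, the set $H = \{h_0, h_1, \dots\}$ is as desired.
\end{proof}

The families that we shall use have the following form. Given $\vec y = (y_1, \dots, y_n) \in X^n$, let
\[
\Lcal(\vec y) = \{\vec U : (\exists m \in \Z)(\forall i \in [n])\ T^{im}y_i \in U_i\}.
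\]
To see that such a family is progressive, one has to find $b$ and $m$ such that $T^b x \in U_1$, $T^{im}y_i \in U_i$ and $T^{b+im}y_i \in U_{i+1}$. If the points $x, y_1, \dots, y_n$ were all equal, taking $b = m$ would do. The next two sections determine when one point can be replaced by another in a system of constraints of this kind.

\section{Cubes and piecewise syndetic sets}\label{sect:cubes}

This section gathers the finite combinatorics. We start with two standard facts.

\begin{lemma}\label{lem:ps}
\leavevmode
\begin{itemize}
\item[(i)] If a finite union of subsets of $\Z^d$ is piecewise syndetic, then so is one of them.
\item[(ii)] If $P \subseteq \Z^d$ is piecewise syndetic and $\varphi : \Z^d \to \Z^{d'}$ is linear with an image of finite index, then $\varphi(P)$ is piecewise syndetic.
\end{itemize}
\end{lemma}
\begin{proof}
(i) It suffices to treat two sets. Suppose that $\Theta = (P_0 \cup P_1) - F$ is thick, and that $P_0 - F$ contains no translate of some finite set~$B$. Every $p$ such that $p + B \subseteq \Theta$ belongs to $P_1 - F - B$, and these points $p$ form a thick set.

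(ii) Let $P - F$ be thick, and let $E$ be finite with $\varphi(\Z^d) - E = \Z^{d'}$. Any finite set $B \subseteq \Z^{d'}$ is included in $\varphi(B') - E$ for some finite~$B'$. If $p + B' \subseteq P - F$, then $\varphi(p) + B \subseteq \varphi(P) - \varphi(F) - E$.
\end{proof}

\begin{definition}[Cubic set, rich set]
An \emph{$r$-cube} in a set $Z \subseteq \Z$ is a tuple $\vec e \in \Z^r$ such that $e_\alpha \in Z$ for every non-empty $\alpha \subseteq [r]$. The entries need not be distinct or non-zero. Let $C_r(Z)$ be the set of $r$-cubes in~$Z$. The set $Z$ is \emph{cubic} if $C_r(Z)$ is non-empty for every $r \geq 1$, and \emph{rich} if $C_r(Z)$ is piecewise syndetic for every $r \geq 1$.
\end{definition}

Both notions are arithmetic, unlike the property of containing $\FS(H)$ for some infinite~$H$.

\begin{lemma}\label{lem:cubes}
\leavevmode
\begin{itemize}
\item[(i)] If a finite union of sets is cubic (resp.\ rich), then so is one of them.
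\item[(ii)] Every thick subset of $\Z$ is rich.
\item[(iii)] If $Z$ has a $qr$-cube, then $Z \cap q\Z$ has an $r$-cube. So if $Z$ is cubic, then so is $Z \cap q\Z$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $Z = Z_0 \cup Z_1$ and fix~$r$. By the finite unions theorem, there is some $R$ such that for every $\vec e \in C_R(Z)$, there are $i < 2$ and pairwise disjoint non-empty sets $\beta_1, \dots, \beta_r \subseteq [R]$ with $(e_{\beta_1}, \dots, e_{\beta_r}) \in C_r(Z_i)$. So if $C_R(Z)$ is non-empty, some $C_r(Z_i)$ is non-empty. If $C_R(Z)$ is piecewise syndetic, a single choice of $i, \beta_1, \dots, \beta_r$ works for a piecewise syndetic set of tuples~$\vec e$. The map $\vec e \mapsto (e_{\beta_1}, \dots, e_{\beta_r})$ is onto $\Z^r$, so $C_r(Z_i)$ is piecewise syndetic by Lemma~\ref{lem:ps}. In both cases, the same $i$ works for infinitely many~$r$, hence for every $r$ by forgetting coordinates.

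(ii) Let $Z$ be thick and fix $r$ and $\ell$. Choose $e_1, \dots, e_r$ successively so that $e_\alpha + [-r\ell, r\ell] \subseteq Z$ whenever $\max \alpha = i$. Then $\vec e + [-\ell,\ell]^r \subseteq C_r(Z)$. So $C_r(Z)$ is thick.

(iii) Split the entries into $r$ groups of $q$ integers. Each group has a non-empty subfamily whose sum is divisible by~$q$.
\end{proof}

We use the Hales--Jewett theorem in the following form.

\begin{lemma}\label{lem:hj}
For every finite set $I$ and every $c \geq 1$, there is some $r \geq 1$ with the following property. For each $\iota \in I$, let $\vec v^{\,\iota}$ be an $r$-tuple of vectors of $\Z^d$. Let $\Sigma$ be the finite set of all sums $a_1 + \dots + a_r$ with $a_i \in \{0\} \cup \{v^\iota_i : \iota \in I\}$. For every $c$-coloring of $\Sigma$, there are a non-empty $\alpha \subseteq [r]$ and such a sum $a$, with $a_i = 0$ for $i \in \alpha$, such that $a + v^\iota_\alpha$ has the color of $a$ for every $\iota \in I$.
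\end{lemma}
\begin{proof}
A word of length $r$ over the alphabet $I \sqcup \{0\}$ determines a sum in $\Sigma$, hence a color. For $r$ large enough, there is a monochromatic combinatorial line. Let $\alpha$ be the set of positions of its variable.
\end{proof}

\begin{definition}[Pattern]
A \emph{pattern} over the forms $L_1, \dots, L_s : \Z^d \to \Z$ is a set $P = \bigcap_{j \in [s]} L_j^{-1}(Z_j)$, where $Z_1, \dots, Z_s$ are arbitrary subsets of $\Z$. We allow $s = 0$, in which case $P = \Z^d$. The pattern is \emph{transverse} to a form $L$ if no $L_j$ is a rational multiple of~$L$.
\end{definition}

The next lemma says that a pattern which is large along one line is large in the whole space. It is a variant of a theorem of Furstenberg and Glasner~\cite{FG}, and the argument is in the spirit of Beiglb\"ock's~\cite{Beiglboeck}.

\begin{lemma}\label{lem:line}
Let $P$ be a pattern over $L_1, \dots, L_s$, and let $v \in \Z^d$ be such that $L_j(v) \neq 0$ for every~$j$. If $G = \{t \in \Z : tv \in P\}$ is syndetic, then $P$ is piecewise syndetic.
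\end{lemma}
\begin{proof}
Let $q = \prod_j |L_j(v)|$ and $\lambda_j = qL_j/L_j(v)$. Then $\lambda_j$ is a form, $\lambda_j(v) = q$, and for all $t, k \in \Z$ and $p \in \Z^d$,
\[
L_j(tv + kqp) = L_j\big((t + k\lambda_j(p))v\big).
\]
So if $t + k\lambda_j(p) \in G$ for every $j$, then $tv + kqp \in P$.

Let $F$ be finite with $G - F = \Z$, and color each integer $t$ by some $\sigma \in F$ such that $t + \sigma \in G$. Let $r$ be given by Lemma~\ref{lem:hj} for $I = [s]$ and $|F|$ colors. Given $p \in \Z^d$, apply the lemma to the constant tuples $\vec v^{\,j} = (\lambda_j(p), \dots, \lambda_j(p))$. We obtain a color $\sigma$, an integer $k \in [r]$, and a form $\lambda$ which is a sum of fewer than $r$ forms among the $\lambda_j$ (with repetitions), such that $\lambda(p) + \sigma + k\lambda_j(p) \in G$ for every~$j$. Hence
\[
\sigma v + \lambda(p)v + kqp \in P.
\]
There are finitely many triples $(\sigma, k, \lambda)$, so one of them works for a piecewise syndetic set of points~$p$. The linear map $p \mapsto \lambda(p)v + kqp$ is injective. Indeed, an element of its kernel is a rational multiple of $v$, and the map multiplies $v$ by $\lambda(v) + kq > 0$. Its image has therefore finite index, and we conclude by Lemma~\ref{lem:ps}(ii).
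\end{proof}

\section{The replacement property}\label{sect:replacement}

We now come to the core of the argument. The following notion is our substitute for proximality.

\begin{definition}[Rich limit]
A point $z'$ is a \emph{rich limit} of $z$ under $S$ if $N_S(z,V) \cap \N$ is rich for every clopen neighborhood $V$ of~$z'$.
\end{definition}

\begin{lemma}\label{lem:rich-limit}
Every non-empty closed invariant set $J \subseteq \omega_S(z)$ contains a rich limit of~$z$.
\end{lemma}
\begin{proof}
Otherwise, by compactness and Lemma~\ref{lem:cubes}(i), there is a clopen set $O \supseteq J$ such that $N_S(z,O) \cap \N$ is not rich. For every $\ell$, the set $\bigcap_{|h| \leq \ell} S^{-h}O$ is a neighborhood of $J$, so it contains $S^t z$ for arbitrarily large~$t$. Thus $N_S(z,O) \cap \N$ is thick, contradicting Lemma~\ref{lem:cubes}(ii).
\end{proof}

For the remainder of this section, fix a minimal set $M \subseteq X$. Note that $\omega(z) = M$ for every $z \in M$, so every point of $M$ has a rich limit in~$M$.

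\begin{definition}[Linked points]
Given $z, z' \in M$, we write $z \link z'$ if for every $r$ and all clopen neighborhoods $V$ of $z$ and $V'$ of $z'$, there is a point $\xi \in V \cap M$ such that $N(\xi,V')$ has an $r$-cube.
\end{definition}

This relation is arithmetic, since it says that for some $\vec e$, the clopen set $V \cap \bigcap_\alpha T^{-e_\alpha}V'$ meets~$M$. It is a closed $\Delta$-invariant subset of $M^2$. If $N(z,V')$ is cubic for every clopen neighborhood $V'$ of $z'$, then $z \link z'$. In particular, $z \link z$, and $z \link z'$ whenever $z'$ is a rich limit of~$z$.

\begin{definition}[Replacement]
A point $z \in M$ \emph{can replace} $z' \in M$ if for every surjective form $L : \Z^d \to \Z$, every pattern $P \subseteq \Z^d$ transverse to $L$ and every clopen set $U \subseteq X$,
\[
P \cap L^{-1}(N(z',U)) \text{ is piecewise syndetic} \ \Longrightarrow\ P \cap L^{-1}(N(z,U)) \text{ is piecewise syndetic.}
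\]
\end{definition}

The idea of the next lemma is that the Hales--Jewett theorem lets us shift the value of $L$ by a vertex of any large enough cube, without leaving the pattern.

\begin{lemma}\label{lem:one-side}
Let $z, z' \in M$. Suppose that $\xi \link \xi'$ for every uniformly recurrent pair $(\xi,\xi')$ in the closure of the $\Delta$-orbit of $(z,z')$. Then $z$ can replace~$z'$.
\end{lemma}
\begin{proof}
Fix $L$, $U$ and a pattern $P$ over $L_1, \dots, L_s$ transverse to $L$. Let
\[
Q' = P \cap L^{-1}(N(z',U)) \qquad \text{and} \qquad Q = P \cap L^{-1}(N(z,U)),
\]
and let $F$ be a finite set such that $\Theta = Q' - F$ is thick.

Fix $w \in \Z^d$ with $L(w) = 1$. By transversality, no $L_j$ vanishes on the whole of $\ker L$. So there are $q \geq 1$ and $u_1, \dots, u_s \in \ker L$ such that $L_j(u_j) = qL_j(w)$ for each~$j$. For all $p \in \Z^d$ and $e \in \Z$, we have $L_j(p + qew) = L_j(p + eu_j)$, and therefore
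\begin{equation}\label{eq:move}
\text{if } p + eu_j \in P \text{ for every } j \in [s], \text{ then } p + qew \in P.
\end{equation}
Let $r$ be given by Lemma~\ref{lem:hj} for $I = F \times [s]$ and $|F|$ colors.

\smallskip
\emph{A minimal set of pairs}.
Let
\[
E = \bigcap_{\ell} \overline{\{\Delta^{L(p)}(z,z') : p + [-\ell,\ell]^d \subseteq \Theta\}}.
\]
This is a decreasing intersection of non-empty closed sets, so $E$ is non-empty. Replacing $p$ with $p \pm w$ shows that $E$ is invariant. Let $J \subseteq E$ be minimal. By hypothesis, $\xi \link \xi'$ for every $(\xi,\xi') \in J$.

\smallskip
\emph{Choosing the cubes}.
Say that a pair $(\xi,\xi')$ is \emph{good} with witness $\vec e \in \Z^r$ if either $\xi' \notin U$, or $T^{qe_\alpha}\xi \in U$ for every~$\alpha$. The pairs which are good with a given witness form a clopen set. We claim that the good pairs are dense in~$J$.

Let $D$ be a non-empty relatively clopen subset of $J$, and let $D_1$ be its first projection, which is closed. The first projection of $J$ is $M$ by minimality of $M$, and finitely many translates of $D$ cover~$J$. So finitely many translates of $D_1$ cover $M$, and $D_1$ has non-empty interior in~$M$. Take $(\xi,\xi') \in D$ with $\xi$ in this interior. If $\xi' \notin U$, this pair is good. Otherwise, since $\xi \link \xi'$, there is some $\eta \in D_1$ such that $N(\eta,U)$ has a $qr$-cube. By Lemma~\ref{lem:cubes}(iii), any pair in $D$ with first coordinate $\eta$ is good. This proves the claim.

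A finite intersection of dense open subsets of $J$ is non-empty. So there is some $\zeta \in J$ such that for every $\sigma \in F$, the pair $\Delta^{L(\sigma)}\zeta$ is good, say with witness $\vec e^{\,\sigma}$. Let $O$ be the clopen set of all pairs $\zeta'$ such that for every $\sigma \in F$, the pair $\Delta^{L(\sigma)}\zeta'$ is good with witness $\vec e^{\,\sigma}$. Then $\zeta \in O$.

\smallskip
\emph{A large set of base points}.
For $(\sigma,j) \in I$, let $\vec v^{\,\sigma,j} = (e^\sigma_1u_j, \dots, e^\sigma_ru_j)$. Let $\Sigma \subseteq \ker L$ be the corresponding finite set of Lemma~\ref{lem:hj}, and let
\[
\Theta_1 = \{p \in \Z^d : p + \Sigma \subseteq \Theta \text{ and } \Delta^{L(p)}(z,z') \in O\}.
\]
We claim that $\Theta_1$ is piecewise syndetic. Since $\zeta$ is uniformly recurrent, there is some $g$ such that $N_\Delta(\zeta,O)$ meets every interval $[t,t+g]$. Let $F_0 = \{0, w, \dots, gw\}$ and let $B \subseteq \Z^d$ be finite. Since $\zeta \in E$, there is some $p$ such that $p + B + F_0 + \Sigma \subseteq \Theta$, and such that $\Delta^{L(p)}(z,z')$ is close enough to $\zeta$ to ensure that for every $a \in B + F_0$,
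\[
\Delta^{L(p+a)}(z,z') \in O \iff \Delta^{L(a)}\zeta \in O.
\]
Then $p + B \subseteq \Theta_1 - F_0$. So $\Theta_1 - F_0$ is thick.

\smallskip
\emph{Reaching $Q$}.
Fix $p \in \Theta_1$, and color each $a \in \Sigma$ by some $\sigma \in F$ such that $p + a + \sigma \in Q'$. Let $a$ and $\alpha$ be given by Lemma~\ref{lem:hj}, let $\sigma$ be the color of $a$, and let $p' = p + a + \sigma$. Then $p' \in Q'$, and $p' + e^\sigma_\alpha u_j \in Q'$ for every~$j$. By~\eqref{eq:move}, the point $p'' = p' + qe^\sigma_\alpha w$ belongs to~$P$.

Since $a \in \ker L$, we have $L(p') = L(p) + L(\sigma)$, so the pair $\Delta^{L(p')}(z,z')$ is good with witness $\vec e^{\,\sigma}$. Its second coordinate lies in $U$ because $p' \in Q'$. Hence $T^{L(p'')}z = T^{L(p') + qe^\sigma_\alpha}z \in U$, and $p'' \in Q$. The difference $p'' - p$ belongs to a finite set $F_1$ which does not depend on~$p$. So $\Theta_1 \subseteq Q - F_1$, and $Q$ is piecewise syndetic.
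\end{proof}

Applied to the pattern of cubes itself, the lemma yields the symmetry needed to replace points in the other direction.

\begin{lemma}\label{lem:two-sides}
If $z \link z'$, then each of $z$ and $z'$ can replace the other.
\end{lemma}
\begin{proof}
The relation $\link$ is closed and invariant, so it contains the orbit closure of any of its pairs. By Lemma~\ref{lem:one-side}, the first point of a linked pair can therefore replace the second. By the same lemma, it remains to prove that if $(\xi,\xi')$ is uniformly recurrent and $\xi \link \xi'$, then $\xi' \link \xi$.

Fix $r$ and clopen neighborhoods $V$ of $\xi$ and $V'$ of $\xi'$. Consider the pattern
\[
P = \{(t,\vec e) \in \Z^{1+r} : (\forall \alpha)\ t + e_\alpha \in N(\xi,V)\},
\]
which is transverse to the form $L(t,\vec e) = t$. The pattern $P \cap L^{-1}(N(\xi',V'))$ contains $(t,\vec 0)$ for every $t$ in the syndetic set $N_\Delta((\xi,\xi'), V \times V')$. By Lemma~\ref{lem:line} with $v = (1,\vec 0)$, it is piecewise syndetic. Since $\xi$ can replace $\xi'$, there is some $(t,\vec e) \in P$ with $T^t\xi \in V'$. Then $\vec e$ is an $r$-cube in $N(T^t\xi,V)$. So $\xi' \link \xi$.
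\end{proof}

Given $z, z' \in M$, we write $z \approx z'$ if there is some $\xi \in M$ such that $z \link \xi$ and $z' \link \xi$.

\begin{theorem}\label{thm:replacement}
The relation $\approx$ is a closed invariant equivalence relation on $M$ containing $\link$. If $z \approx z'$, then $z$ can replace~$z'$.
\end{theorem}
\begin{proof}
The relation $\approx$ is the projection of a closed invariant subset of $M^3$, so it is closed and invariant. It is symmetric by definition. Since $\link$ is reflexive, $\approx$ is reflexive and contains $\link$. The last assertion follows from Lemma~\ref{lem:two-sides}.

To prove transitivity, observe first that if $z \approx z'$ and $N(z,U)$ is rich for some clopen set $U$, then $N(z',U)$ is rich. Indeed, $C_r(N(z,U))$ is a pattern over the forms $\vec e \mapsto e_\alpha$, which are surjective and pairwise non-proportional. We can replace $z$ by $z'$ in these forms one at a time, and the pattern remains piecewise syndetic.

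Now let $z \approx z' \approx z''$, and let $\xi \in M$ be a rich limit of $z$. By the observation, $N(z'',V)$ is rich for every clopen neighborhood $V$ of~$\xi$. So $z \link \xi$ and $z'' \link \xi$, that is, $z \approx z''$.
\end{proof}

The equivalence classes are recurrent in a strong sense.

\begin{lemma}\label{lem:class}
For every $\approx$-class $Y$, every clopen set $O \supseteq Y$ and every cubic set $Z$, there is some $t \in Z$ such that $T^tY \subseteq O$.
\end{lemma}
\begin{proof}
Let $R$ be the set of points of $M$ which are equivalent to a point of $M \smallsetminus O$. It is closed and disjoint from~$Y$. Fix $y \in Y$. Since $T^tY$ is the class of $T^ty$, if the conclusion fails then $Z \subseteq N(y,R)$. By compactness and Lemma~\ref{lem:cubes}(i), there is then a point $z \in R$ such that $N(y,V)$ is cubic for every clopen neighborhood $V$ of~$z$. So $y \link z$, and $z \in Y$, a contradiction.
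\end{proof}

\section{Building solutions from arithmetic comprehension}\label{sect:solutions}

In this section, we fix a set $A \subseteq \N$ with characteristic function $x$, a minimal set $M \subseteq \omega(x)$, and a rich limit $y \in M$ of $x$, which exists by Lemma~\ref{lem:rich-limit}. We let $Y$ be the $\approx$-class of~$y$. We first prove that the families of section~\ref{sect:progressive} are progressive.

\begin{lemma}\label{lem:progressive}
If $\vec y \in Y^n$ is uniformly recurrent under $\tau_n$, then $\Lcal(\vec y)$ is progressive for~$x$.
\end{lemma}
\begin{proof}
For a condition $\vec U$, let $G(\vec U) = N_{\tau_n}(\vec y, U_1 \times \dots \times U_n)$. This set is syndetic if $\vec U \in \Lcal(\vec y)$, and empty otherwise. Fix $\vec U \in \Lcal(\vec y)$ and let $y_0 = y$.

\smallskip
\emph{Solving the constraints with $y$ in place of $x$}.
On $\Z^2$, the forms $(b,m) \mapsto m$ and $(b,m) \mapsto b + im$ for $0 \leq i < n$ are surjective, pairwise non-proportional, and non-zero at $(1,1)$. The pattern
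\[
\{(b,m) : m \in G(\vec U) \text{ and } T^{b+im}y_{i+1} \in U_{i+1} \text{ for } 0 \leq i < n\}
\]
contains $(m,m)$ for every $m \in G(\vec U)$, so it is piecewise syndetic by Lemma~\ref{lem:line}. By Theorem~\ref{thm:replacement}, we can replace $y_{i+1}$ by $y_i$ in the $i$th constraint, for each $i$ in turn. Thus
\[
\{(b,m) : m \in G(\vec U) \text{ and } T^{b+im}y_i \in U_{i+1} \text{ for } 0 \leq i < n\}
\]
is piecewise syndetic, hence has an element $(b_0,m_0)$. This means that $T^{b_0}y \in U_1$ and $m_0 \in G(\vec U^{b_0})$. In particular, $G' = G(\vec U^{b_0})$ is syndetic.

\smallskip
\emph{Going back to $x$}.
Let $F$ be finite with $G' - F = \Z$, and color each integer $t$ by some $\sigma \in F$ such that $t + \sigma \in G'$. Let $r$ be given by Lemma~\ref{lem:hj} for $I = [n-1]$ and $|F|$ colors. Let $q$ be any positive multiple of $n!$. Since $y$ is a rich limit of $x$, the set $N(x,T^{-b_0}U_1) \cap \N$ is cubic. By Lemma~\ref{lem:cubes}(iii), it has an $r$-cube $\vec e$ whose entries are multiples of~$q$.

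Apply Lemma~\ref{lem:hj} to the tuples $\vec v^{\,i} = \vec e/i$. We obtain a non-empty $\alpha \subseteq [r]$ and an integer $m$ such that $m \in G'$ and $m + e_\alpha/i \in G'$ for $1 \leq i < n$. Let $b = b_0 + e_\alpha$. Then $T^bx \in U_1$. Moreover $T^{im}y_i \in U_i$ for every $i \in [n]$, and for $1 \leq i < n$,
\[
T^{b+im}y_i = T^{b_0 + i(m + e_\alpha/i)}y_i \in U_{i+1}.
\]
So $m \in G(\vec U^b)$, and $\vec U^b \in \Lcal(\vec y)$. Finally $b \geq b_0 + q$, and $q$ can be taken arbitrarily large.
\end{proof}

It remains to start the construction. This is easy if we allow a translation.

\begin{proof}[Proof of Theorem~\ref{thm:translate}]
Since $A$ is piecewise syndetic, there are some $g$ and a point of $\omega(x)$ which has a $1$ among any $g$ consecutive positions. Choose $M$ inside its orbit closure. Then $N(y,K)$ is syndetic.

Let $J$ be a minimal subset of $\omega_{\tau_n}(y, \dots, y)$, and let $\vec y \in J$ be a rich limit of $(y, \dots, y)$ under $\tau_n$. Then $\vec y$ is uniformly recurrent. For each $i$ and each clopen neighborhood $V$ of $y_i$, the set $\{m : T^{im}y \in V\}$ is cubic, hence so is $N(y,V)$. So $y \link y_i$, and $\vec y \in Y^n$.

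The pattern $\{(t,m) : (\forall i \in [n])\ T^{t+im}y \in K\}$ is piecewise syndetic by Lemma~\ref{lem:line} with $v = (1,0)$. Replacing $y$ by $y_i$ in the $i$th constraint, for each $i$ in turn, we obtain $t$ and $m$ such that $T^{t+im}y_i \in K$ for every $i \in [n]$. So $(T^{-t}K, \dots, T^{-t}K) \in \Lcal(\vec y)$. By Lemmas~\ref{lem:progressive} and~\ref{lem:construction}, there is an infinite set $H$ such that $\FS^{\leq n}(H) \subseteq N(x,T^{-t}K) = A - t$. The statement about colorings follows from Lemma~\ref{lem:ps}(i).
\end{proof}

To avoid the translation, we try to choose all the coordinates of $\vec y$ inside $K$, one after the other. The next lemma shows that if this fails, then the complement of $A$ contains a solution to the full theorem of Hindman. We allow $j = 0$, in which case $\vec y$ is the empty tuple.

\begin{lemma}\label{lem:dichotomy}
Let $\vec y \in X^j$ be uniformly recurrent under $\tau_j$. One of the following holds.
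\begin{itemize}
\item[(a)] There is some $y' \in Y \cap K$ such that $(\vec y, y')$ is uniformly recurrent under $\tau_{j+1}$.
\item[(b)] There is an infinite set $H \subseteq \N$ such that $\FS(H) \cap A = \emptyset$.
\end{itemize}
\end{lemma}
\begin{proof}
Call a decreasing sequence $E_0 \supseteq E_1 \supseteq \dots$ of non-empty subsets of $\N$ \emph{additive} if for every $s$ and every $m \in E_s$, there is some $s'$ such that $m + E_{s'} \subseteq E_s$. Each term $E_s$ of an additive sequence is infinite, since it has no largest element. It even contains $\FS(H)$ for some infinite~$H$. Indeed, suppose that we have chosen finitely many elements whose sums all lie in~$E_s$. Take $s' \geq s$ such that $m + E_{s'} \subseteq E_s$ for each of these sums~$m$, and choose a new element in~$E_{s'}$.

\smallskip
\emph{Synchronizing $x$ and $y$}.
Let $c = j+1$. Consider the map $S = \tau_j \times T^c \times T^c$ on $X^{j+2}$, the point $\xi = (\vec y, x, y)$, and the closed invariant set
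\[
\Omega = \{(\vec z, z, z') \in X^j \times M \times M : z \approx z'\}.
\]
For every $s$, the set of positive multiples of $c(s+1)$ in $N(x,[y]_s)$ is cubic, by Lemma~\ref{lem:cubes}(iii). By Lemma~\ref{lem:class}, it has an element $g_s$ such that $T^{g_s}y \in [Y]_s$. Every limit point of the sequence $S^{g_s/c}\xi$ belongs to $X^j \times \{y\} \times Y \subseteq \Omega$. So $\omega_S(\xi) \cap \Omega$ is non-empty. Let $J$ be a minimal subset of it.

\smallskip
\emph{Two additive sequences}.
For every $s$, let
\begin{align*}
E'_s &= \{m \in \N : S^m\xi \in [J]_s \text{ and } \tau_j^m\vec y \in [\vec y\,]_s\},\\
E_s &= \{m \in E'_s : T^{cm}Y \subseteq [Y]_s\}.
\end{align*}
The set $N_S(\xi,[J]_s) \cap \N$ is thick, as in the proof of Lemma~\ref{lem:rich-limit}, and $N_{\tau_j}(\vec y,[\vec y\,]_s)$ is syndetic. So $E'_s$ is non-empty. If $m \in E'_s$, then $S^{-m}[J]_s$ is a neighborhood of $J$ and $\tau_j^{-m}[\vec y\,]_s$ is a neighborhood of $\vec y$. So $m + E'_{s'} \subseteq E'_s$ for every large enough $s'$, and the sequence $(E'_s)$ is additive.

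In particular, $E'_s$ is cubic, and so is $cE'_s = \{cm : m \in E'_s\}$. By Lemma~\ref{lem:class}, $E_s$ is non-empty. If $m \in E_s$, then $T^{-cm}[Y]_s$ is a neighborhood of $Y$, so it contains $[Y]_{s'}$ for every large enough~$s'$. It follows that $m + E_{s'} \subseteq E_s$ for every large enough $s'$. Thus $(E_s)$ is additive as well. We have two cases.

\smallskip
Case 1: $cE_s \cap A = \emptyset$ for some $s$. Take an infinite set $H_0$ such that $\FS(H_0) \subseteq E_s$. Then (b) holds with $H = cH_0$.

\smallskip
Case 2: for every $s$, there is some $m_s \in E_s$ such that $cm_s \in A$. By the definition of $E_s$, any limit point of the sequence $S^{m_s}\xi$ belongs to $J$ and has the form $(\vec y, y', z)$ with $z \in Y$. Since $T^{cm_s}x \in K$ for every $s$, we have $y' \in K$. Since $J \subseteq \Omega$, we have $y' \approx z$, so $y' \in Y$. Finally, $(\vec y, y', z)$ is uniformly recurrent under $S = \tau_{j+1} \times T^c$, so $(\vec y, y')$ is uniformly recurrent under $\tau_{j+1}$. Thus (a) holds.
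\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Starting from the empty tuple, apply Lemma~\ref{lem:dichotomy} $n$ times. This requires no induction in the theory, since $n$ is standard. If (b) holds at some step, we are done. Otherwise, we obtain a tuple $\vec y \in (Y \cap K)^n$ which is uniformly recurrent under $\tau_n$. Then $(K, \dots, K) \in \Lcal(\vec y)$, as witnessed by $m = 0$. By Lemmas~\ref{lem:progressive} and~\ref{lem:construction}, there is an infinite set $H$ such that $\FS^{\leq n}(H) \subseteq N(x,K) = A$. Given $f : \N \to 2$, taking $A = f^{-1}(0)$ yields a solution to $\HT^{\leq n}_2$.
\end{proof}

\begin{corollary}\label{cor:jumps}
There is a constant $C$ such that for every $n \geq 1$, every coloring $f : \N \to 2$ has a solution to $\HT^{\leq n}_2$ computable in $f^{(Cn)}$. Moreover, $\acap \vdash (\forall n)\HT^{\leq n}_2$. In particular, $(\forall n)\HT^{\leq n}_2$ does not imply $\acaplus$ over~$\rca$.
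\end{corollary}
\begin{proof}
We use a well-known fact: if $\aca \vdash (\forall B)(\exists D)\theta(B,D)$ with $\theta$ arithmetic, then for some standard $c$, $\aca$ proves that $D$ can be chosen computable in $B^{(c)}$. Otherwise, by the compactness theorem, some model of $\aca$ would contain a set $B$ with no witness computable in any standard jump of~$B$. The sets computable in these jumps would then form a model of $\aca$ in which the statement fails.

The existence of $M$ and $y$, and Lemmas~\ref{lem:construction} and~\ref{lem:dichotomy}, have this form, with $n$ and $j$ as number variables. Fix a constant $c$ which works for these three statements. Now argue in $\acap$, and fix $n$ and $A$. Choose $M$ and $y$ computable in $A^{(c)}$. By induction on $j \leq n$, the set $A^{(c(j+1))}$ computes either a tuple in $(Y \cap K)^j$ which is uniformly recurrent under $\tau_j$, or an infinite set $H$ such that $\FS(H) \cap A = \emptyset$. This statement is arithmetic in the sequence of the first $c(n+1)$ jumps of $A$, so the induction is available. The family $\Lcal(\vec y)$ is computable in the jump of $\vec y$, so we obtain a solution computable in $A^{(c(n+2)+1)}$. We can take $C = 3c+1$. The last assertion holds because the arithmetic sets form a model of $\acap$ which does not contain $\emptyset^{(\omega)}$.
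\end{proof}

\section{Questions}\label{sect:questions}

We conclude with what the method leaves open. The second alternative of Theorem~\ref{thm:main} removes one color on a whole set $\FS(H)$, which suggests an induction on the number of colors. To continue inside $\FS(H)$, however, one needs a solution whose elements are sums over disjoint subsets of~$H$. This is the \emph{apartness} condition of~\cite{CKLZ}. Our construction does not provide it, since we have no control on the integer $b_0$ of Lemma~\ref{lem:progressive}, for example on its divisibility by powers of~$2$.

\begin{question}
Does $\aca$ prove $\HT^{\leq 3}_3$?
\end{question}

Theorem~\ref{thm:translate} holds in $\aca$ for all lengths at once. In the proof of Theorem~\ref{thm:main}, each coordinate of $\vec y$ costs a fixed number of jumps.

\begin{question}
Does $\aca$ prove $(\forall n)\HT^{\leq n}_2$?
\end{question}

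Last, now that $\HT^{\leq 2}_2$ is known to follow from $\aca$, one can ask about it the question that was asked in~\cite{Patey} about the tree theorem for pairs.

\begin{question}
Does $\HT^{\leq 2}_2$ admit cone avoidance?
\end{question}

\end{document}
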